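\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Fb}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\ngl}{\mathrm{negl}}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Vortex lines in the mixed phase]{The vortex lines of the three dimensional Ginzburg-Landau model in the mixed phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study minimizers of the Ginzburg-Landau functional in a smooth three dimensional sample, for applied fields $(\ln\kappa)^{1+\gamma}/\kappa\leq H\leq b_0\kappa$. We prove that, outside a thin boundary layer, every vortex line runs almost parallel to the applied field, is oriented like the field, and continues across the sample. The lines are located with a precision much finer than their mean spacing, and no exceptional lines are discarded. We also obtain the energy and the number of lines in every mesoscopic region.
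\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be a bounded smooth domain. The Ginzburg-Landau energy of a superconductor filling $\Omega$, placed in a field of intensity $H$ and direction $e_3=(0,0,1)$, is
\begin{equation}\label{eq-GL}
\mathcal E(\psi,\Ab)=\int_\Omega\Big(|(\nabla-i\kappa H\Ab)\psi|^2+\frac{\kappa^2}2(1-|\psi|^2)^2\Big)dx+\kappa^2H^2\int_{\R^3}|\curl\Ab-e_3|^2dx .
\end{equation}
Here $\psi\in H^1(\Omega;\C)$, $\Div\Ab=0$ and $\Ab-\Fb\in\dot H^1(\R^3)$, where $\Fb(x)=(-x_2/2,x_1/2,0)$. We write $\mathcal E_0(\psi,\Ab;U)$ for the first integral taken over $U\subset\Omega$. Minimizers exist, satisfy $|\psi|\leq1$, and solve the Ginzburg-Landau equations; see \cite{FH}.

For large $\kappa$, the first critical field $H_{C_1}$ is of order $\ln\kappa/\kappa$ and the second critical field $H_{C_2}$ is of order $\kappa$. Between them lies the mixed phase. In Abrikosov's picture, the field then crosses the sample along many lines parallel to $e_3$, on which $\psi$ vanishes.

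In two dimensions the vortices are points, and much of this picture is established \cite{SS00,SS,SS12,CK}. In three dimensions, Kachmar \cite{K} proved that
\begin{equation}\label{eq-K}
\min\mathcal E\sim|\Omega|\,\kappa H\ln\sqrt{\kappa/H}\qquad\text{if }\ln\kappa/\kappa\ll H\ll\kappa,
\end{equation}
and that the averaged vorticity converges to the applied field. He left open the existence of the expected lines of zeros, and pointed out the difficulty of locating the set $\{|\psi|\leq1/2\}$. The regime $H\approx\kappa$ is treated in \cite{FK}, and the mean field limit for $H\approx\ln\kappa/\kappa$ in \cite{BJOS}. These results concern averages. They would not detect a small fraction of lines that are tilted, reversed, or closed into rings. Individual lines have been described when their number stays bounded: near $H_{C_1}$ by Rom\'an, Sandier and Serfaty \cite{RSS1,RSS2}, and without magnetic field in \cite{LR,CJ}.

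This paper describes every line in the bulk of the mixed phase. Put
$$t=\ln\sqrt{\kappa/H},\qquad \ell_B=(\kappa H)^{-1/2},\qquad \ell_*=\sqrt t\,\ell_B .$$
The magnetic length $\ell_B$ is the order of the mean spacing between lines. Given $\gamma>0$, we assume that
\begin{equation}\label{eq-hyp}
\kappa H\geq t^{1+\gamma}\qquad\text{and}\qquad H\leq b_0\kappa ,
\end{equation}
where $b_0$ is a small constant. This covers all fields $(\ln\kappa)^{1+\gamma}/\kappa\leq H\leq b_0\kappa$. Since $\ell_*\leq t^{-\gamma/2}$, the set
$$\Omega_{\rm bulk}=\{x\in\Omega:\ \dist(x,\partial\Omega)\geq\ell_*\ln^3t\}$$
omits only a thin layer. We write $x=(x_\bot,x_3)$.

\begin{thm}\label{thm-main}
Let $\gamma>0$. There exist $b_0,c,C>0$, depending only on $\gamma$ and $\Omega$, with the following property. Assume \eqref{eq-hyp}, let $(\psi,\Ab)$ minimize \eqref{eq-GL}, and let $x_0\in\Omega_{\rm bulk}$. Put
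$$\delta_*=e^{-t^c}\ell_B,\qquad \mathcal Q=\{x:\ |x_\bot-x_{0,\bot}|\leq\ell_*,\ |x_3-x_{0,3}|\leq\ell_*\}.$$
Then there is a family of at most $Ct$ Lipschitz graphs, with repetitions allowed,
$$\{(g_i(x_3),x_3):\ |x_3-x_{0,3}|\leq2\ell_*\},\qquad |g_i'|\leq t^{-c},$$
such that:
\begin{enumerate}
\item Every point of every graph is within $\delta_*$ of a zero of $\psi$.
\item Every point of $\mathcal Q$ where $|\psi|\leq1/2$ is within $\delta_*$ of a graph.
\item If $\Delta\subset\mathcal Q$ is a horizontal disc and $\partial\Delta$ is at distance more than $\delta_*$ from the graphs, then the degree of $\psi$ along $\partial\Delta$ equals the number of graphs crossing $\Delta$.
\item Every horizontal disc $\Delta\subset\mathcal Q$ of radius at least $t^{-c}\ell_*$ is crossed by $\frac{\kappa H}{2\pi}|\Delta|\big(1+O(t^{-c})\big)$ graphs.
\end{enumerate}
\end{thm}

Along the way we prove a local form of \eqref{eq-K}, valid in every mesoscopic ball.

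\begin{thm}\label{thm-local}
Under the assumptions of Theorem~\ref{thm-main}, for $t^{-c}\ell_*\leq r\leq\ell_*$,
$$\mathcal E_0\big(\psi,\Ab;B(x_0,r)\big)=|B(x_0,r)|\,\kappa H\ln\sqrt{\kappa/H}\,\big(1+O(t^{-c})\big).$$
\end{thm}

Theorem~\ref{thm-main} has the following consequences for the vortex set $\mathcal V=\{|\psi|\leq1/2\}$.

\begin{corol}\label{corol}
Under the assumptions of Theorem~\ref{thm-main}:
\begin{enumerate}
\item Within $\delta_*$ of each point of $\mathcal V\cap\Omega_{\rm bulk}$ passes a graph over an interval of the $x_3$ axis, of slope at most $2t^{-c}$, which stays within $4\delta_*$ of the zeros of $\psi$ and has both ends outside $\Omega_{\rm bulk}$.
\item If $\Delta\subset\mathcal Q$ is a horizontal disc with $\dist(\partial\Delta,\mathcal V)>2\delta_*$, then the degree of $\psi$ along $\partial\Delta$ is nonnegative. It is positive if $\Delta$ meets $\mathcal V$.
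\end{enumerate}
\end{corol}

Thus, at the resolution $\delta_*\ll\ell_B$, the bulk contains no vortex ring, no tilted line and no line opposed to the field. We do not prove that distinct graphs stay apart or that they form a lattice. We do not describe the zero set below the scale $\delta_*$, or in the boundary layer.

The proof has two stages. In units of $\ell_B$, a line costs $\pi t$ per unit length, up to a fixed normalization of the energy. In a ball of radius $\sqrt t$, this line tension is comparable with the interaction between lines. There we exploit the convexity of the mean field energy, and show that the current is small in every such ball.

In a slightly smaller ball the line tension dominates. The total interaction energy is still far larger than the energy of one line, so it cannot be treated as an error. We reproduce it in a test configuration by translating the lines at random, independently of each other. The remaining error is smaller than the energy of a single line. It follows that no line can be substantially shortened and no two lines can be profitably reconnected. A tilted line would cross a nearly vertical one, and this is then impossible.

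Several ingredients come from earlier work. We use the projection method of \cite{HKL}, the ball construction of \cite{Je,Sa}, the Jacobian estimates of \cite{JS} as a model, and minimal connections \cite{BCL}. Proposition~\ref{prop-nu} is a localized variant of Rom\'an's vortex approximation \cite{Ro}, which builds on \cite{Sa2}. Local energy laws for other models are proved in \cite{ACO,RNS}. The crossing argument resembles the $L^\infty$ bounds of optimal transport \cite{GO}, and Proposition~\ref{prop-clear} is a clearing-out statement in the spirit of \cite{LR,BBO}.

Section~\ref{sec:ap} contains a priori estimates. Lower and upper bounds are proved in Sections~\ref{sec:lb} and~\ref{sec:ub}. Theorem~\ref{thm-local} is proved in Section~\ref{sec:loc}, and Theorem~\ref{thm-main} in Section~\ref{sec:lines}.

\medskip
\noindent{\it Remark on notation.}
\begin{itemize}
\item Constants depend only on $\gamma$ and $\Omega$, and $f\lesssim g$ means $f\leq Cg$. We always take $b_0$ small, that is, $t$ large. The $r$-neighborhood of a set $U$ is $U^r$.
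\item A \emph{polygon} $\Gamma$ is a finite list of oriented segments, with repetitions allowed. We write $|\Gamma|$ for its length, $|\Gamma|(U)$ for its length in $U$, and $\langle\Gamma,X\rangle=\int_\Gamma X\cdot dl$. It has \emph{density} $M$ if $|\Gamma|(B(x,r))\leq Mr$ for all $x$ and all $r\leq1$.
\item A polygonal path is \emph{chord-arc} if its length between any two points is at most twice their distance.
\end{itemize}

\section{A priori estimates of minimizers}\label{sec:ap}

\subsection{Rescaling}
Let $L=\sqrt{\kappa H}$, $\varepsilon=e^{-t}$, $u(x)=\psi(x/L)$ and $A(x)=L\Ab(x/L)$. Put $B=\curl A$, $D=\nabla-iA$, and
$$e(v)=\tfrac12|Dv|^2+\frac{(1-|v|^2)^2}{4\varepsilon^2},\qquad E(v;U)=\int_Ue(v),\qquad j_v=\IM(\bar v\,Dv).$$
We abbreviate $e=e(u)$ and $j=j_u$. The vorticity is $\mu=\curl(j+A)$. We have $\mathcal E_0(\psi,\Ab;U)=2L^{-1}E(u;LU)$, and the lengths $\ell_B$, $\ell_*$ become $1$, $\sqrt t$. The map $u$ minimizes $E$ in every ball of $L\Omega$ for its own boundary values. Moreover,
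$$-D^2u=\varepsilon^{-2}(1-|u|^2)u,\qquad \Div j=0\quad\text{in }L\Omega,\qquad \curl B=L^{-2}j\,\mathbf 1_{L\Omega}\quad\text{in }\R^3.$$

Let $v_0$ be the usual lattice configuration for the potential $\Fb$ (see \cite{AyS} and \cite[Section~2]{K}). It is independent of $x_3$ and has vortices of degree one on a square lattice of cell area $2\pi$. If $d$ is the distance to the vortex lines, its modulus is $\min(1,d/\varepsilon)$, and its covariant phase gradient is periodic and bounded by $1/d+C$. Its energy per unit volume is $t/2+O(1)$.

Testing \eqref{eq-GL} with $(v_0,\Fb)$ gives $\|j\|_{L^2}^2\lesssim tL^3$. Hence $\|\nabla B\|_{L^2(\R^3)}\lesssim\sqrt{t/L}$. As in \cite[Section~4]{K}, the Sobolev inequalities, the curl-div estimate and \eqref{eq-hyp} give
\begin{equation}\label{eq-field}
\|\nabla(A-\Fb)\|_{L^6(\R^3)}+[A-\Fb]_{C^{0,1/2}(\R^3)}\lesssim\lambda:=t^{(1-\gamma)/4}.
\end{equation}
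When $v_0$ is used in a ball of radius $r$, we multiply it by a linear phase that removes the value of $A-\Fb$ at the center. The remaining potential is $O(\lambda\sqrt r)$.

From now on $x_0$ denotes the rescaled base point. We set
$$R=\sqrt t\,\ln^2t,\qquad \cO=B(x_0,20R).$$
Then $B(x_0,40R)\subset L\Omega$. After a linear change of gauge, $|A|\lesssim t$ in this ball. Elliptic estimates at scale $\varepsilon$ give $|\nabla u|\lesssim1/\varepsilon$ in $B(x_0,30R)$.

We fix the parameters
$$p=\min\Big(\frac\gamma{240},\frac1{6000}\Big),\quad T=t^{p/100},\quad s=e^{-T},\quad\sigma=s^{10},\quad\ell=\sigma^{10},\quad\delta=e^{-\sqrt T}.$$
A quantity is \emph{negligible}, written $\ngl$, if it is $O(s^\theta)$ for an absolute constant $\theta>0$. It stays negligible when multiplied by a fixed power of $t$ or of $1/\delta$. Also, $\varepsilon$ is smaller than every fixed power of $s$.

Let $\vartheta$ be a smooth radial probability density supported in the unit ball, and let $\vartheta_r=r^{-3}\vartheta(\cdot/r)$. With $G=1/(4\pi|x|)$, define
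$$K_r*X=\curl\big((G-\vartheta_r*G)*X\big).$$
The kernel $K_r$ is the Biot-Savart kernel multiplied by a radial function with values in $[0,1]$ that vanishes for $|x|\geq r$. If $\Div X=0$, then
\begin{equation}\label{eq-Kr}
X-\vartheta_r*X=\curl(K_r*X)=K_r*\curl X .
\end{equation}
We also use Poincar\'e's lemma in the following form: a bounded divergence free field $X$ on a ball of radius $r$ is the curl of a field bounded by $r\|X\|_\infty$.

\subsection{A comparison lemma}
The next lemma compares $u$ with a map that has different boundary values. For a map $v$ we write $\tilde v=v/\max(|v|,1/2)$.

\begin{lem}\label{lem-comp}
Let $\cB\subset B(x_0,30R)$ be a ball of radius $r\geq\delta^3$. Let $v\in H^1(\cB)$ satisfy $|v|\leq1$ and have trace in $H^1(\partial\cB)$. Put $\Sigma=\int_{\partial\cB}(e(u)+e(v))$. Then
$$\sqrt{E(u;\cB)}\leq\sqrt{E(v;\cB)}+C\sqrt\Xi$$
for each of the two choices
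\begin{equation}\label{eq-Xi}
\Xi=t\big(r\sqrt\Sigma+\varepsilon\Sigma\big)+1,\qquad\Xi=tT\int_{\partial\cB}|j-j_v|+s^{10}(\Sigma+1).
\end{equation}
\end{lem}
\begin{proof}
Let $w=u\bar v$ on $\partial\cB$, and let $[w]^2$ be the Dirichlet integral of its harmonic extension. Since $\nabla w=\bar vDu+u\overline{Dv}$, the nonmagnetic energy of $w$ on the sphere is $O(\Sigma)$. Extend $w$ to a map $w_1$ that is constant along radii in a layer of thickness $\varepsilon$ and harmonic inside. Then $|w_1|\leq1$ and $\int|\nabla w_1|^2\lesssim[w]^2+\varepsilon\Sigma$.

For $a\in\C$ with $|a|\leq1/4$, put $M_a(z)=(z-a)/(1-\bar az)$ and
$$P_a(z)=M_a^{-1}\Big(\frac{M_a(z)}{\max(|M_a(z)|,\varepsilon^2)}\Big).$$
On the unit disc, $|P_a(z)-z|\lesssim1-|z|$ and $|\nabla P_a(z)|\lesssim1/\max(|z-a|,\varepsilon^2)$. Also $|P_a(z)|=1$ unless $|z-a|\lesssim\varepsilon^2$. Define
$$\hat w=w_1+\min\big(1,\dist(\cdot,\partial\cB)/\varepsilon\big)\big(P_a(w_1)-w_1\big).$$
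Averaging over $a$, we find a value of $a$ for which
$$\int_\cB|\nabla\hat w|^2+\varepsilon^{-2}(1-|\hat w|^2)^2\lesssim t[w]^2+t\varepsilon\Sigma+\varepsilon^2|\cB| .$$
We have $|D(v\hat w)|\leq|Dv|+|\nabla\hat w|$ and $1-|v\hat w|^2\leq(1-|v|^2)+(1-|\hat w|^2)$. So $\sqrt{E(v\hat w;\cB)}$ exceeds $\sqrt{E(v;\cB)}$ by at most the square root of the last integral.

The trace of $v\hat w$ is $u|v|^2$. Contract $v\hat w$ to the concentric ball of radius $r-\varepsilon$. By \eqref{eq-field}, this raises $\sqrt E$ by at most $\varepsilon^{1/4}$. In the remaining layer interpolate linearly between $u|v|^2$ and $u$, at a cost $O(\varepsilon\Sigma+\varepsilon^{1/2})$. Minimality of $u$ gives the claim with $\Xi=t[w]^2+t\varepsilon\Sigma+\varepsilon^{1/2}$.

It remains to estimate $[w]^2\approx\iint|w(x)-w(y)|^2|x-y|^{-3}$. The dyadic range $|x-y|\approx h$ contributes at most $C\min(r^2/h,h\Sigma)$. This gives the first choice.

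For the second, put $\tilde w=\tilde u\,\overline{\tilde v}$. Then $\|w-\tilde w\|_{L^2}^2\lesssim\varepsilon^2\Sigma$, so $[w-\tilde w]^2\lesssim\varepsilon\Sigma$. Also
$$|\nabla\tilde w|\leq|j-j_v|+C(2-|u|^2-|v|^2)(|Du|+|Dv|),$$
and the last term has integral $O(\varepsilon\Sigma)$. Each dyadic range contributes at most $C\min(\|\nabla\tilde w\|_{L^1},h\Sigma)$ to $[\tilde w]^2$. Use the first bound for the $O(T)$ ranges with $h\geq s^{11}$, and the second for the others.
\end{proof}

\subsection{Rough energy bounds}
Put $\Phi(x,r)=r^{-1}E(u;B(x,r))$.

\begin{prop}\label{prop-rough}
For $x\in\cO$ and $0<\rho\leq r\leq\sqrt t$,
\begin{equation}\label{eq-mono}
\sqrt{\Phi(x,\rho)}\leq\sqrt{\Phi(x,r)}+C(r^2+\lambda r^{3/2}),\qquad\Phi(x,r)\lesssim t^2 .
\end{equation}
In particular $E(u;\cO)\lesssim tR^3\leq t^3$. If $|u(x)|\leq1/2$, then $\Phi(x,\varepsilon)\gtrsim1$.
\end{prop}
\begin{proof}
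The Pohozaev identity expresses $r^2\partial_r\Phi$ as the sum of
$$r\int_{\partial B(x,r)}|D_ru|^2+\frac1{2\varepsilon^2}\int_{B(x,r)}(1-|u|^2)^2$$
and a Lorentz force term bounded by $r\int_{B(x,r)}|B||j|$. By \eqref{eq-field}, $\|B\|_{L^2(B(x,r))}\lesssim r^{3/2}+\lambda r$. Hence $\partial_r\sqrt\Phi\geq-C(r+\lambda\sqrt r)$, which gives the first inequality.

Let $f(r)=E(u;B(x,r))$ for $\sqrt t\leq r\leq2\sqrt t$. By averaging, some magnetic translate of $v_0$ has energy $O(t^2)$ on $\partial B(x,r)$. Its energy in the ball is $O(t^{5/2})$. Use the first choice in \eqref{eq-Xi}, noting that $\Sigma\lesssim r^2/\varepsilon^2$. This gives
$$f\lesssim t^{5/2}+t^{3/2}\sqrt{f'} .$$
If $f(\sqrt t)$ exceeds a large multiple of $t^{5/2}$, then $f'\gtrsim f^2/t^3$ on the whole interval. Integrating $(1/f)'$ then gives $f(\sqrt t)\lesssim t^{5/2}$. So this bound holds in all cases, and the second inequality follows from the first. The last assertion follows from $|\nabla u|\lesssim1/\varepsilon$.
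\end{proof}

We shall use Lemma~\ref{lem-comp} in averaged form. Let $v$ be a possibly random map on a ball $B(x,r_0)\subset\cO$, with $|v|\leq1$ and expected energy at most $t^6$. Let $I\subset[\delta^3,r_0]$ be an interval with $|I|\geq s$. Write $\bar E(\cdot)$ for $E(\cdot\,;B(x,r))$ averaged over $r\in I$ and over $v$. The second choice in \eqref{eq-Xi} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq-comp}
\bar E(u)\leq\bar E(v)+C\sqrt{\bar E(v)\,\bar\Xi}+C\bar\Xi,\qquad\bar\Xi=\frac{tT}{|I|}\,\mathbb E\int_{|y-x|\in I}|j-j_v|\,dy+s .
\end{equation}

\section{Lower bound of the energy}\label{sec:lb}

We separate the energy of the cores,
$$e^\sharp=e\,\mathbf 1_{\{e>\sigma^{-10}\}},$$
from the rest. Let $\tilde\mu=\curl\IM(\overline{\tilde u}\nabla\tilde u)$. This field is divergence free, vanishes where $|u|>1/2$, and satisfies $|\tilde\mu|\lesssim\varepsilon^{-2}\mathbf 1_{\{|u|\leq1/2\}}\lesssim e$. Since
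$$|j+A-\IM(\overline{\tilde u}\nabla\tilde u)|\lesssim(1-|u|^2)(|\nabla u|+|A|),$$
we have, for $X$ compactly supported in $\cO$,
\begin{equation}\label{eq-mumu}
|\langle\mu-\tilde\mu,X\rangle|\lesssim\varepsilon t^C\|\nabla X\|_\infty .
\end{equation}

We use the ball construction in the following form (\cite{Je,Sa}; see \cite[Chapter~4]{SS}). Let $w$ be a planar map that is unimodular outside finitely many discs of total radius $r_0$, and let $r_1>r_0$. These discs can be covered by disjoint discs of total radius $r_1$. On each new disc contained in the domain, of degree $d$, the integral of $\frac12|\nabla w|^2$ outside the initial discs is at least $\pi|d|\ln(r_1/r_0)$.

\begin{lem}\label{lem-dual}
Fix $m\geq1$. Let $X$ be supported in $B(x_0,19R)$, with $|X|\leq1$ and $|\nabla X|\leq s^{-m}$. Then, with $t_-=t-C_mT$,
$$|\langle\mu,X\rangle|\leq\frac2{t_-}\int|X|\,e^\sharp+s^m,$$
and the same holds for $\tilde\mu$.
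\end{lem}
\begin{proof}
By \eqref{eq-mumu} it suffices to treat $\tilde\mu$, with a smaller additive error. Take a partition of unity at scale $s^{3m}$ and freeze $X$ on the support of each member. The error is $O(s^{2m}t^3)$. It therefore suffices to treat $X=f\mathbf n$, where $\mathbf n$ is a unit vector, $0\leq f\leq1$ and $|\nabla f|\lesssim s^{-3m}$, with an additive error equal to any prescribed power of $s$.

Slice $\cO$ by planes orthogonal to $\mathbf n$. Call a slice bad if its energy exceeds $s^{-m_1}$. The bad heights have measure at most $t^3s^{m_1}$. On these slices, integrate by parts and use the Cauchy-Schwarz inequality. Their total contribution is $O(t^C\|\nabla f\|_\infty s^{m_1/2})$, which is acceptable for large $m_1$.

On a good slice, the gradient bound lets us cover $\{|u|\leq1-1/t\}$ by $O(t^4s^{-m_1})$ discs of radius $\varepsilon$. Apply the ball construction to $u/|u|$ with $r_1=s^{m_2}$. Note that $\frac12|\nabla u|^2\leq(1+1/t)e+Ct^3$. So each final disc $\Delta$ that meets the support of $f$, of degree $d$, satisfies
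$$\int_\Delta\tilde\mu\cdot\mathbf n=2\pi d,\qquad\pi|d|\,t_-\leq\int_\Delta e^\sharp+C\sigma^{-10}|\Delta| .$$
Freezing $f$ on these discs and summing gives the claim on the slice, with error $O(s^{m_2-m_1-3m}+\sigma^{-10}s^{2m_2})$. Choose $m_2$ large and integrate over the slices.
\end{proof}

Only finitely many values of $m$ will occur, so we fix $t_-=t-CT$. For $U\subset B(x_0,18R)$ and $\sigma\leq r\leq\sqrt t$, we have
\begin{gather}
\frac{t_-}2\int_U|\vartheta_r*\mu|\leq\int_{U^r}e^\sharp+\ngl,\qquad\frac12\int_U|\vartheta_r*j|^2\leq\int_{U^r}(e-e^\sharp)+\ngl,\label{eq-lb}\\
\int_U|j-\vartheta_r*j|\lesssim r\int_{U^{2r}}\big(|\vartheta_\sigma*\mu|+|B|\big)+\sigma t^3.\label{eq-L1}
\end{gather}
The first bound is Lemma~\ref{lem-dual} applied to $X=\vartheta_r*X_0$, with $|X_0|\leq\mathbf 1_U$. The second is Jensen's inequality: indeed $|j|^2\leq2e$, and the part of $j$ in $\{e>\sigma^{-10}\}$ has $L^1$ norm $O(t^3\sigma^5)$. For the third, \eqref{eq-Kr} and $|\curl j|\lesssim e+|B|$ give $\|j-\vartheta_\sigma*j\|_{L^1}\lesssim\sigma t^3$. Then apply \eqref{eq-Kr} to $\vartheta_\sigma*j$.

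\begin{prop}\label{prop-nu}
There is a polygon $\nu$ with at most $t^3/\ell$ segments, made of closed curves and of curves with ends outside $B(x_0,R)$, such that:
\begin{enumerate}
\item[(a)] $|\langle\mu-2\pi\nu,X\rangle|\lesssim\ell t^3\|\nabla X\|_\infty$ for $X$ supported in $B(x_0,R)$.
\item[(b)] $\pi t_-|\nu|(U)\leq\int_{U^{4\ell}}e^\sharp+\ell^2$ for every Borel set $U$.
\item[(c)] Every point of $\nu$ is within $3\ell$ of a zero of $u$.
\item[(d)] $|\nu|(B(x,r))\lesssim r\big(1+\Phi(x,r+8\ell)/t\big)$ for all $x\in\cO$ and $r>0$. In particular $\nu$ has density $O(t)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition~\ref{prop-rough}, the set $\{|u|\leq1/2\}\cap B(x_0,3R)$ is covered by $O(t^3/\varepsilon)$ balls of radius $\varepsilon$. Put $M=t^3/\ell$ and $s'=s^{1000}$. A random translate of the cubic grid of side $\ell$ has the following three properties with positive probability:
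\begin{itemize}
\item $O(M)$ of these balls meet the faces;
\item none of them comes within $\varepsilon^{2/3}$ of an edge;
\item the integral of $|\tilde\mu|$ over the $2s'$-neighborhood of the faces is $O(Ms')$.
\end{itemize}
Fix such a grid and keep the cubes $Q$ that meet $B(x_0,2R)$.

On each face, merge the traces of the balls into disjoint discs. These discs lie inside the faces, their total radius is $O(M\varepsilon)$, and their degrees satisfy $\sum|d_i|\lesssim M$. In each disc with $d_i\neq0$ choose a zero $p_i$ of $u$. For a Lipschitz function $\zeta$, with the outward orientation of $\partial Q$,
\begin{equation}\label{eq-cube}
\int_Q\tilde\mu\cdot\nabla\zeta=2\pi\sum_{p_i\in\partial Q}d_i\zeta(p_i)+O(M^2\varepsilon\|\nabla\zeta\|_\infty),\qquad\sum_{p_i\in\partial Q}d_i=0 .
\end{equation}

Let $\nu_Q$ be a shortest union of segments with boundary $\sum d_i\delta_{p_i}$. By duality \cite{BCL}, $|\nu_Q|=\sum d_i\zeta(p_i)$ for some $1$-Lipschitz function $\zeta$. Mollify $\zeta$ at scale $s'$, use \eqref{eq-cube}, cut off the gradient within $2s'$ of $\partial Q$, and apply Lemma~\ref{lem-dual}. We obtain
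$$\pi t_-|\nu_Q|\leq\int_Qe^\sharp+\text{error},$$
and the errors sum to less than $\ell^2$.

The polygon $\nu_0=\sum\nu_Q$ has no boundary in $B(x_0,2R)$. To prove (a) for $\nu_0$, replace $X$ in each cube by its value at the center, and use \eqref{eq-cube} with a linear $\zeta$.

Decompose $\nu_0$ into curves and discard those shorter than $\ell$. Cut the others into arcs of length between $\ell/2$ and $\ell$, and replace each arc by its chord. This defines $\nu$. Each replacement changes $\langle\nu_0,X\rangle$ by at most $C\ell\|\nabla X\|_\infty$ times the length replaced, so (a) persists. Properties (b) and (c) follow from the construction, and (b) gives (d) for $r\geq\ell$. For $r<\ell$, the number of chords meeting $B(x,r)$ is at most $C|\nu_0|(B(x,3\ell))/\ell$, which gives (d) again.
\end{proof}

\section{Upper bound of the energy}\label{sec:ub}

We now build a map with prescribed vortex lines. The main feature of the estimate is that the interaction between lines enters only through the smoothed current $Y$, and with the exact constant.

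\begin{prop}\label{prop-ub}
Let $\cB\subset\cO$ be a ball, and let $\Gamma=P_0+P_1+\dots+P_n$ be a polygon without boundary in $\cB^1$. Assume that:
\begin{itemize}
\item $n\leq t^3$, $|\Gamma|\leq t^3$, and $\Gamma$ has at most $\ell^{-2}$ segments;
\item $P_1,\dots,P_n$ are chord-arc paths;
\item $P_0$ has density $O(t)$ and at most $t^3$ boundary points in $\cB^1$.
\end{itemize}
Let $Y\in L^2(\cB;\R^3)$ satisfy $\|Y\|_{L^2}^2\leq t^4$ and $\curl(Y+A)=2\pi\vartheta_\sigma*\Gamma$. Then there is a random map $v\in H^1(\cB)$, with $|v|\leq1$, such that $\mathbb E\|j_v-Y\|_{L^1(\cB)}\lesssim st^3$ and, for every ball $U\subset\cB$,
\begin{equation}\label{eq-ub}
\mathbb E\,E(v;U)\leq\frac12\int_U|Y|^2+\pi(t+CT)\sum_{k\geq1,\ P_k\cap U^{2s}\neq\emptyset}|P_k|+Ct^2|P_0|(U^{2s})+\ngl .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1. The energy of one piece.} For a polygon $P$ put
$$y_P=2\pi K_s*P,\qquad m_P=\min\big(1,\dist(\cdot,P)/\varepsilon\big)^2.$$
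Then $m_P|y_P|(x)\lesssim\int_{|z-x|\leq s}(\varepsilon+|x-z|)^{-2}d|P|(z)$. Squaring and integrating, we find, for $P$ of density $M$,
\begin{equation}\label{eq-crude}
\int_Um_P^2|y_P|^2\lesssim\iint_{z\in U^s,\ |z-z'|\leq2s}\frac{d|P|(z)\,d|P|(z')}{\varepsilon+|z-z'|}\lesssim tM\,|P|(U^s).
\end{equation}
For a chord-arc path with at most $\ell^{-2}$ segments we claim that
\begin{equation}\label{eq-sharp}
\frac12\int m_P^2|y_P|^2\leq\pi(t+CT)|P|+\ngl .
\end{equation}
Let $d=\dist(\cdot,P)$ and $d_0=\ell^8$. The region $d\geq d_0$ contributes $O(T|P|)$, by the computation in \eqref{eq-crude} with $d_0$ in place of $\varepsilon$. The chord-arc property gives $|y_P|\lesssim1/d$. Hence the ball of radius $4\sqrt{d_0}$ about each vertex contributes $O(t\sqrt{d_0})$, and the total over the vertices is negligible. At any remaining point, the part of $P$ within distance $\sqrt{d_0}$ is a single straight segment. There $|y_P|\leq1/d+C/\sqrt{d_0}$. Integration in cylindrical coordinates gives at most $(\pi t+C)|P|$, which proves \eqref{eq-sharp}.

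\emph{Step 2. The test map.} Let $\xi_0,\dots,\xi_n$ be independent random vectors with law $\vartheta_\sigma$. Translate $P_k$ by $\xi_k$, and restore its boundary in $\cB^1$ by adding segments of length at most $\sigma$. Call $\mathcal C$ the union of these connecting segments, and $\Gamma^\xi$ the resulting polygon. It has no boundary in $\cB^{1/2}$.

The field $\vartheta_s*(\Gamma^\xi-\vartheta_\sigma*\Gamma)$ is divergence free in $\cB$ and is $O(\sigma t^3s^{-4})$. By Poincar\'e's lemma, $2\pi$ times this field is the curl of a field $Y_0=O(s^5)$. Write $y_k$ and $m_k$ for $y_P$ and $m_P$ with $P=P_k+\xi_k$. Set
$$Y^\xi=Y+\sum_k(y_k-\mathbb Ey_k)+y_{\mathcal C}+Y_0 .$$
By \eqref{eq-Kr}, $\curl(Y^\xi+A)=2\pi\Gamma^\xi$ in $\cB$. Thus $Y^\xi+A=\nabla\varphi$ away from $\Gamma^\xi$, for a phase $\varphi$ defined modulo $2\pi$. Define
$$v=me^{i\varphi},\qquad m=\min(m',m_{\mathcal C}),\qquad m'=\min_km_k .$$
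Then $|Dv|^2=|\nabla m|^2+m^2|Y^\xi|^2$ and $j_v=m^2Y^\xi$. We have $\|K_s\|_{L^1}\lesssim s$ and $K_s\in L^{4/3}$, and the set $\{m<1\}$ has volume $O(\varepsilon^2t^3)$. The $L^1$ estimate follows.

\emph{Step 3. The expected energy.} The gradient and potential terms of $m$ contribute at most $C|\Gamma^\xi|(U^\varepsilon)+\ngl$. The polygon $\mathcal C$ has density $O(t^3)$ and length $O(\sigma t^3)$. So \eqref{eq-crude} shows that $m\,y_{\mathcal C}$ is negligible in $L^2$, and so is $Y_0$.

Put $Y_1=Y-\sum_k\mathbb Ey_k$. If $m'\neq m_k$ at a point, then $m_l<1$ there for some $l\neq k$. Therefore
$$\Big|m'\Big(Y_1+\sum_ky_k\Big)-Y_1-\sum_km_ky_k\Big|\leq\sum_l\mathbf 1_{\{m_l<1\}}\Big(|Y_1|+\sum_{k\neq l}m_k|y_k|\Big).$$
At each point, the event $\{m_l<1\}$ has probability $O(\varepsilon^2t^3\sigma^{-3})$, and it is independent of $\xi_k$ for $k\neq l$. So the right side has negligible expected $L^2$ norm. Also
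$$|\mathbb E(y_k-m_ky_k)|\lesssim\sigma^{-3}\|(1-m_k)y_k\|_{L^1},$$
which is negligible. It remains to estimate $Y+\sum_k(m_ky_k-\mathbb E\,m_ky_k)$. By independence, its expected square norm in $L^2(U)$ is at most
$$\int_U|Y|^2+\sum_k\mathbb E\int_Um_k^2|y_k|^2 .$$
Apply \eqref{eq-crude} for $k=0$ and \eqref{eq-sharp} for $k\geq1$. All the main terms are bounded by a power of $t$, so the cross terms with negligible quantities are negligible.
\end{proof}

\section{The energy in mesoscopic balls}\label{sec:loc}

Proposition~\ref{prop-rough} gives $\int_{B(x,\sqrt t)}|j|\lesssim t^2$. We now gain a power of $t$.

\begin{prop}\label{prop-j}
For every $x\in B(x_0,R)$, we have $\int_{B(x,\sqrt t)}|j|\lesssim t^{2-10p}$.
\end{prop}
\begin{proof}
Take $x$ as the origin and write $B_r=B(0,r)$. Put
$$a=60p\leq\min(\gamma/4,1/100),\qquad h=t^{1/2-a},\qquad\varrho=t^{2a},$$
and $J=\vartheta_h*j$, $\bar A=\vartheta_h*A$, $\omega=\vartheta_h*\mu=\curl(J+\bar A)$. Define the mean field energy
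$$F_r(J')=\int_{B_r}\frac12|J'|^2+\frac t2|\curl(J'+\bar A)|,$$
and let $\bar F$ be its average over $r\in I=[R,2R]$.

\emph{Step 1. Lower bound.} By \eqref{eq-lb}, \eqref{eq-L1} and Proposition~\ref{prop-rough},
\begin{equation}\label{eq-Jb}
F_{5R}(J)\lesssim tR^3,\qquad\int_{B_{2R}}|j-J|\lesssim hR^3 .
\end{equation}
Lemma~\ref{lem-dual} and \eqref{eq-mono} give the pointwise bounds
$$|J|\lesssim t/h,\qquad|\nabla J|+|\omega|\lesssim\varrho,\qquad|\nabla\omega|\lesssim\varrho/h .$$
Apply \eqref{eq-lb} with $U=B_{r-h}$ and average over $r$. The omitted shells account for a fraction $O(h/R)$ of $F_{2R}(J)$. Hence
\begin{equation}\label{eq-s1}
\bar E(u)\geq\bar F(J)-CtR^3t^{-a}.
\end{equation}

\emph{Step 2. Upper bound.} Let $\zeta_0$ be a standard cutoff, equal to $1$ on $B_{R/2}$ and supported in $B_R$. For a large constant $C_1$, put
$$\zeta=\zeta_0\exp\Big(-\frac{\sqrt{t+|y|^2}}{C_1\sqrt t}\Big),\qquad\chi=1-\zeta^2,\qquad\mathcal A=\chi J+\bar A,\qquad\omega'=\curl\mathcal A .$$
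Then $|\nabla\mathcal A|\lesssim\varrho$, $|\nabla\omega'|\lesssim\varrho/h$ and $F_{2R}(\chi J)\lesssim tR^3$. We approximate $\omega'$ by vortex lines.

Cover $B_{4R}$ by a grid of cubes $Q$ of side $d=t^{1/5}$. Round the integral of $\mathcal A$ along each edge to the nearest element of $2\pi\mathbb Z$. Let $\mathcal A_1$ be the lowest order edge element interpolant (Whitney form) of these numbers, and let $\omega_1=\curl\mathcal A_1$. Then
$$|\mathcal A_1-\mathcal A|\lesssim\varrho d,\qquad|\omega_1-\omega'|\lesssim\varrho d/h+d^{-2}.$$
On each face $f$, the normal component of $\omega_1$ is constant. Its flux is $2\pi n_f$, with $n_f\in\mathbb Z$ and $|n_f|\lesssim\varrho d^2$.

Divide $f$ into $|n_f|$ cells of equal area and of diameter $O(d/\sqrt{|n_f|})$. In each cell choose a point carrying the sign of the flux. In each cube, join the points by a minimal connection $\Gamma_Q$. The duality formula and the divergence theorem give
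\begin{equation}\label{eq-GQ}
2\pi|\Gamma_Q|\leq\int_Q|\omega_1|+C\sqrt\varrho\,d^2\leq\int_Q|\omega'|+Ct^{-a}|Q| .
\end{equation}
The polygon $\Gamma=\sum\Gamma_Q$ has no boundary in $B_{4R}$. The divergence free measure $\mathcal D=2\pi\Gamma-\omega_1$ has zero flux through each face.

For $X$ supported in $B_{4R}$, freeze $X$ at the center of each cube and integrate by parts. On each face there remains the difference of two linear functions. Its constant part does not contribute, because the flux is zero. We obtain
$$|\langle\mathcal D,X\rangle|\lesssim\varrho d^4\sum_Q\sup_{3Q}|\nabla X| .$$
It follows that, on $B_{2R+1}$,
$$|\vartheta_R*\mathcal D|\lesssim\varrho d/R,\qquad|(K_R-K_d)*\mathcal D|\lesssim\varrho d\ln t .$$
Also, $|\vartheta_\sigma*K_d*\mathcal D|$ is bounded by $C\varrho d$ plus a sum of $O(\varrho d^2)$ terms $C(\sigma+\dist(\cdot,S))^{-1}$, one for each nearby segment $S$. So its mean square on a cube is $O(\varrho^2d^2T)$.

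Choose $Y_0=O(\varrho d)$ on $B_{2R}$ with $\curl Y_0=\vartheta_\sigma*\vartheta_R*\mathcal D$, and put
$$Y=\vartheta_\sigma*(\mathcal A_1+K_R*\mathcal D)+Y_0-A .$$
Then $\curl(Y+A)=2\pi\vartheta_\sigma*\Gamma$. Since $|\bar A-A|\lesssim\lambda\sqrt h$, we have
\beg in{equation}\label{eq-Y}
\int_{B_{2R}}|Y-\chi J|^2\lesssim R^3(\varrho^2d^2T+\lambda^2h)\lesssim R^3t^{1-2a}.
\end{equation}

Apply Proposition~\ref{prop-ub} with $P_0=\emptyset$, taking the individual segments as the paths $P_k$. By \eqref{eq-GQ} and \eqref{eq-Y},
$$\bar E(v)\leq\bar F(\chi J)+CtR^3t^{-a}.$$
On $B_{2R}\setminus B_R$ we have $\chi=1$. So \eqref{eq-Jb} and \eqref{e q-Y} give $\bar\Xi\lesssim TtR^3t^{-a}$. Combining \eqref{eq-comp} and \eqref{eq-s1}, we get
\begin{equation}\label{eq-s2}
\bar F(J)-\bar F(\chi J)\lesssim t^{5/2-a/3}.
\end{equation}

\emph{Step 3. Convexity.} The function $\phi(w)=|w|-w_3$ is nonnegative and sublinear, and $\phi(\zeta^2e_3+w)\leq4|w|^2/\zeta^2$. We have
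$$\omega'=\chi\omega+\zeta^2\curl\bar A-2\zeta\nabla\zeta\times J .$$
Therefore
$$\phi(\omega')\leq\phi(\omega)+2|\curl\bar A-e_3|\,\mathbf 1_{B_R}+16|\nabla\zeta|^2|J|^2 .$$
For $r\in I$, the fields $\omega'$ and $\omega$ have the same integral over $B_r$, since $\chi J-J$ is supported in $B_R$. By \eqref{eq-field}, $\int_{B_R}|\curl\bar A-e_3|\lesssim R^3t^{-\gamma/4}$. As $1-\chi^2\geq\zeta^2$, \eqref{eq-s2} yields
$$\int\zeta^2|J|^2\leq16t\int|\nabla\zeta|^2|J|^2+Ct^{5/2-a/3}.$$
Now $|\nabla\zeta|^2\leq2\zeta^2/(C_1^2t)+O(t^{-10})$. Taking $C_1=10$, we absorb the gradient term and find $\int_{B_{\sqrt t}}|J|^2\lesssim t^{5/2-20p}$. The Cauchy-Schwarz inequality and \eqref{eq-Jb} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
Let $x\in B(x_0,R/2)$ and $t^{1/2-p}\leq r\leq\sqrt t$. We show that
\begin{equation}\label{eq-local}
E(u;B(x,r))=\frac t2|B(x,r)|\big(1+O(t^{-p})\big),
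\end{equation}
which is the assertion in rescaled variables.

Let $f$ be supported in $B(x,5\sqrt t)$, with $0\leq f\leq1$ and $|\nabla f|\lesssim t^p/r$. We have
$$\langle\mu,fe_3\rangle=\int fB_3+\int j\cdot\curl(fe_3).$$
So Proposition~\ref{prop-j} and \eqref{eq-field} give
\begin{equation}\label{eq-flux}
\Big|\langle\mu,fe_3\rangle-\int f\Big|\lesssim t^{2-9p}/r+t^{3/2-\gamma/4}\lesssim t^{-5p}r^3 .
\end{equation}
Choose $f$ supported in $B(x,r)$ and equal to $1$ on $B(x,r-rt^{-p})$. Lemma~\ref{lem-dual} then gives the lower bound in \eqref{eq-local}.

For the upper bound, use \eqref{eq-comp} with $v=v_0$ and $I=[r,r+rt^{-p}]$. By \eqref{eq-field}, $\bar E(v_0)=\frac t2|B(x,r)|(1+O(t^{-p}))$. By Proposition~\ref{prop-j},
$$\bar\Xi\lesssim\frac{tT}{rt^{-p}}\big(t^{2-10p}+r^3(1+\lambda\sqrt r)\big)\lesssim Tt^{-5p}\,tr^3 .$$
This proves the upper bound.
\end{proof}

\section{The vortex lines}\label{sec:lines}

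Put
$$r_1=t^{(1-p)/2},\qquad N=r_1^2=t^{1-p},\qquad\eta=t^{-p/4}.$$
By \eqref{eq-local}, \eqref{eq-mono} and Proposition~\ref{prop-nu}(d), for $x\in B(x_0,R/2)$ and $\rho\leq10r_1$,
\begin{equation}\label{eq-N}
\Phi(x,\rho)\lesssim tN,\qquad|\nu|(B(x,\rho))\lesssim N\rho .
\end{equation}
The inequality $N\ll t$ is what allows us to resolve a single line.

\subsection{Shortening and reconnection}
A \emph{modification} of $\nu$ in a closed ball is a pair $(\alpha,\beta)$ of polygons in that ball with the same boundary, where $\alpha$ is a part of $\nu$. Its \emph{gain} is $(1-\eta)|\alpha|-(1+\eta)|\beta|$.

\begin{prop}\label{prop-min}
Let $x\in B(x_0,R/4)$ and $\delta^2\leq\rho\leq r_1$. Every modification in $\overline{B(x,\rho)}$ has gain at most
$$C\,\frac Tt\,|\nu|(B(x,2\rho))+\ngl ,$$
and hence at most $\eta\rho$.
\end{prop}
\begin{proof}
The second bound follows from the first and \eqref{eq-N}. All balls below are centered at $x$. By averaging, choose $\rho'\in(\rho,2\rho)$ such that $\nu$ crosses $\partial B_{\rho'}$ transversally, at $O(N)$ points, and such that $u$ has negligible energy within distance $10\sqrt s$ of this sphere. Let $(\alpha,\beta)$ be a modification in $\overline{B_{\rho'}}$ whose gain is nonnegative and within $\eta\ell$ of the supremum. It suffices to bound this gain.

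\emph{Step 1. The modified lines.} Remove $\alpha$ from the part of $\nu$ in $\overline{B_{\rho'}}$ and add $\beta$. The result decomposes into $O(N)$ paths joining the crossing points, and some loops. Replacing a subpath of length $l$ by its chord, of length $l'$, increases the gain by at least $(1-\eta)l-(1+\eta)l'$. So $l'\geq(1-3\eta)l$ whenever $l\geq\ell$. Likewise, the loops have total length at most $\ell$.

Discard the loops. Cut each path into equal arcs of length between $\ell$ and $2\ell$, leaving it whole if it is shorter, and replace the arcs by their chords. By the inequality just proved, the resulting paths $P_1,\dots,P_n$ are chord-arc. They satisfy
$$\sum|P_k|\leq|\nu|(B_{\rho'})-|\alpha|+|\beta| .$$
Let $P_0$ be the part of $\nu$ outside $B_{\rho'}$, and put $\Gamma=P_0+\sum P_k$. Then
\begin{equation}\label{eq-flat}
|\langle\Gamma-(\nu-\alpha+\beta),X\rangle|\lesssim\ell t^3\|\nabla X\|_\infty .
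\end{equation}

\emph{Step 2. The change of the current.} Let $J=\vartheta_\sigma*j$, and let $Z_0$ be the Biot-Savart field of $2\pi\vartheta_\sigma*(\beta-\alpha)$. Outside $B_{\rho'+\sigma}$ it is a gradient $\nabla\Theta$. Extend $\Theta$ to the ball by inversion, which does not increase the Dirichlet integral, and put $Z=Z_0-\nabla\Theta$. Then $Z$ is supported in $\overline{B_{\rho'+\sigma}}$, and $\curl Z=2\pi\vartheta_\sigma*(\beta-\alpha)$.

By \eqref{eq-N} and Step 1, each of $\alpha$ and $\beta$ has length $O(Nr)$ in any ball of radius $r\geq\sigma$. Their integrals against $(\sigma+|\cdot-y|)^{-1}$ are therefore $O(NT)$, uniformly in $y$. Hence
$$\|Z\|_{L^2}^2\lesssim NT(|\alpha|+|\beta|).$$
By \eqref{eq-N}, the mean of $|J|$ over any ball of radius $r\leq\rho$ centered in $B_{4\rho}$ is $O(\sqrt{tN}/\max(r,\sigma))$. So \eqref{eq-Kr} and Poincar\'e's lemma give $J=\curl\Pi$ in $B_{3\rho}$, with $|\Pi|\lesssim T\sqrt{tN}$. Since $\int J\cdot Z=\int\Pi\cdot\curl Z$, we conclude that
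\begin{equation}\label{eq-Z}
\int_{B_{3\rho}}\big(|J+Z|^2-|J|^2\big)\lesssim T\sqrt{tN}\,(|\alpha|+|\beta|).
\end{equation}

\emph{Step 3. Comparison.} By Proposition~\ref{prop-nu}(a) and \eqref{eq-flat}, the curl of $J+Z+\vartheta_\sigma*A$ differs from $2\pi\vartheta_\sigma*\Gamma$ by $O(\ell t^3\sigma^{-4})$. Also $|\vartheta_\sigma*A-A|\lesssim\lambda\sqrt\sigma$. So there is a field $Y=J+Z+O(s)$ on $B_{3\rho}$ with $\curl(Y+A)=2\pi\vartheta_\sigma*\Gamma$. Let $v$ be the map given by Proposition~\ref{prop-ub}.

Use \eqref{eq-comp} with $I=[\rho'+\sqrt s,\rho'+2\sqrt s]$. In the corresponding shell $Z=0$, so the expected integral of $|j-j_v|$ is $O(st^C)$. Thus $\bar\Xi$ is negligible. By the choice of $\rho'$, Proposition~\ref{prop-nu}(b) and \eqref{eq-lb}, the length of $\nu$ and the integral of $|J|^2$ within $5\sqrt s$ of $\partial B_{\rho'}$ are negligible. For every $r\in I$ we therefore have
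\begin{align*}
E(u;B_r)&\geq\frac12\int_{B_r}|J|^2+\pi t_-|\nu|(B_{\rho'})-\ngl,\\
\mathbb E\,E(v;B_r)&\leq\frac12\int_{B_r}|J+Z|^2+\pi(t+CT)\big(|\nu|(B_{\rho'})-|\alpha|+|\beta|\big)+\ngl .
\end{align*}
Together with \eqref{eq-Z}, this gives
$$|\alpha|-|\beta|\leq CT\sqrt{N/t}\,(|\alpha|+|\beta|)+C\frac Tt|\nu|(B_{2\rho})+\ngl .$$
Since $T\sqrt{N/t}=Tt^{-p/2}\ll\eta$, the proposition follows.
\end{proof}

\subsection{The direction of the lines}
We parametrize the curves of $\nu$ by arclength. A closed curve of length less than $\delta^2$ is called a \emph{short loop}. All other curves are called \emph{long}.

\begin{prop}\label{prop-dir}
Consider an arc of a long curve, of length $\rho\in[\delta^2,r_1/2]$, with midpoint in $B(x_0,R/8)$. Its chord is $\rho\,(e_3+O(\eta^{1/4}))$.
\end{prop}
\begin{proof}
Proposition~\ref{prop-min} with $\beta=\emptyset$ excludes closed curves with length in $[\delta^2,r_1]$. Taking for $\beta$ a chord, it shows that an arc of length $\rho\in[\delta^2,r_1]$ has a chord of length at least $(1-C\eta)\rho$. If $\tau$ is the direction of this chord, the mean square deviation of the tangent from $\tau$ is $O(\eta)$. So the arc follows its chord up to $C\sqrt\eta\,\rho$, and any subarc of comparable length has chord direction $\tau+O(\sqrt\eta)$.

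There are $O(T)$ dyadic scales between $\delta^2$ and $r_1$. Hence the chord directions of all these arcs with a given midpoint agree up to $CT\sqrt\eta\lesssim\eta^{1/4}$. It suffices to treat an arc $\alpha_1$ of length $r_1/2$, with midpoint $x$ and chord direction $\tau_1$.

We first find a nearly vertical arc passing close to $x$. Let $r_2=t^{1/2-p}$. Let $f$ be a cutoff supported in $B(x,r_2)$ and equal to $1$ on $B(x,r_2-r_2t^{-p})$. By \eqref{eq-flux}, \eqref{eq-local} and Proposition~\ref{prop-nu},
$$\langle\nu,fe_3\rangle\geq(1-Ct^{-p})\frac{|B(x,r_2)|}{2\pi},\qquad|\nu|(B(x,r_2+1))\leq(1+Ct^{-p})\frac{|B(x,r_2)|}{2\pi}.$$
In the first integral, replace the tangent at each point by its average over the parameter interval of length one centered there. Closed curves are parametrized periodically. The error is $O(\|\nabla f\|_\infty r_2^3)$. So at some point $x'\in B(x,r_2)$ this average has third component at least $1-Ct^{-p}$. The point $x'$ lies on a long curve. By the preceding paragraph, the arc $\alpha_2$ of length $r_1/2$ with midpoint $x'$ has chord direction $\tau_2=e_3+O(\eta^{1/4})$.

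If $\alpha_1$ and $\alpha_2$ overlap on the same curve, their union is an arc of length at most $r_1$. Then $\tau_1=\tau_2+O(\sqrt\eta)$. Otherwise, take $\alpha=\alpha_1+\alpha_2$, and let $\beta$ consist of the two segments joining the start of each arc to the end of the other. Since $r_2\leq\sqrt\eta\,r_1$, the endpoints of $\alpha_i$ are $x\pm\frac14r_1\tau_i+O(\sqrt\eta\,r_1)$. Thus
$$|\alpha|=r_1,\qquad|\beta|=\tfrac12r_1|\tau_1+\tau_2|+O(\sqrt\eta\,r_1).$$
Proposition~\ref{prop-min} gives $2-|\tau_1+\tau_2|\lesssim\sqrt\eta$, that is, $|\tau_1-\tau_2|\lesssim\eta^{1/4}$.
\end{proof}

\subsection{Location of the vortex set}

\begin{prop}\label{prop-clear}
If $x\in B(x_0,R/8)$ and $|u(x)|\leq1/2$, then $B(x,\delta/100)$ meets a long curve.
\end{prop}
\begin{proof}
Suppose that this ball meets only short loops. Let $\rho\leq\delta/200$ be comparable to $\delta$. Apply Proposition~\ref{prop-min} with $\beta=\emptyset$, and with $\alpha$ the union of the loops meeting $B(x,\rho/2)$. This gives
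$$|\nu|(B(x,\rho/2))\leq t^{-1/2}|\nu|(B(x,2\rho))+\ngl .$$
Iterating thirty times and using \eqref{eq-N}, we find $\delta_1$, comparable to $\delta$, with $|\nu|(B(x,4\delta_1))\lesssim t^{-14}\delta_1$.

Put $\rho=t^{-4}\delta_1$. By \eqref{eq-mono}, $|\vartheta_{\delta_1}*j|\lesssim t/\delta_1$. By \eqref{eq-L1}, Proposition~\ref{prop-nu}(a) and \eqref{eq-field},
$$\int_{B(x,2\rho)}|j|\lesssim\rho^3t/\delta_1+\delta_1\big(t^{-14}\delta_1+\delta_1^3+\lambda\delta_1^{5/2}\big)+\ngl\lesssim t^{-3}\rho^2 .$$
Use \eqref{eq-comp} with $I=[\rho,2\rho]$ and $v(y)=e^{iA(x)\cdot y}$, for which $|Dv|=|j_v|\leq1$. We get $\bar E(v)\lesssim\rho^3$ and $\bar\Xi\lesssim\rho/t$. Hence $\Phi(x,\rho)\lesssim1/t$. Then \eqref{eq-mono} gives $\Phi(x,\varepsilon)\lesssim1/t$, which contradicts Proposition~\ref{prop-rough}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take $c=p/200$, so that $\delta_*$ rescales to $\delta$. Cut the long curves in $B(x_0,R/8)$ into arcs of length $\delta/100$, and replace these arcs by their chords. By Proposition~\ref{prop-dir}, we obtain upward oriented graphs over the $x_3$ axis, of slope $O(\eta^{1/4})\leq t^{-c}$.

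Consider each passage of such a curve through the doubled cylinder $2\mathcal Q$. Continue it in both directions until it covers the heights $|x_3-x_{0,3}|\leq2\sqrt t$. It stays in $B(x_0,10\sqrt t)$. Let $\mathcal G$ be the family obtained. Since $|\nu|(B(x_0,10\sqrt t))\lesssim t^{3/2}$, it has $O(t)$ members.

Assertion (1) follows from Proposition~\ref{prop-nu}(c). By Proposition~\ref{prop-clear}, every point of $\frac32\mathcal Q$ where $|u|\leq1/2$ is within $\delta/50$ of $\mathcal G$. This proves (2). It also shows that the short loops near $\mathcal Q$ lie within $\delta/25$ of $\mathcal G$.

For (3), let $X=\vartheta_{\delta/4}*(e_3\,\mathcal H^2|_\Delta)$. Its curl is supported within $\delta/4$ of $\partial\Delta$, where $|u|>1/2$. Hence $\langle\tilde\mu,X\rangle=2\pi\deg(u,\partial\Delta)$. Each short loop, and each cycle formed by an arc and its chord, lies in a small ball on which $\curl X=0$. So $\langle\nu,X\rangle=\langle\mathcal G,X\rangle$, and this is the number of graphs crossing $\Delta$. By \eqref{eq-mumu} and Proposition~\ref{prop-nu}(a), the two integers differ by a negligible amount. They are therefore equal.

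For (4), let $\Delta$ have radius $r\geq t^{1/2-c}$ and be crossed by $n$ graphs. Put $\theta=t^{-p/20}$, which is much larger than the slope. Let $f_0(x_3)$ be a standard bump function of width $r$ about the height of $\Delta$. Let $f_\pm(x_\bot)$ be radial cutoffs such that $f_-$ passes from $1$ to $0$ between the radii $(1-2\theta)r$ and $(1-\theta)r$, and $f_+$ between $(1+\theta)r$ and $(1+2\theta)r$. The slope bound gives
$$\langle\mathcal G,f_-f_0e_3\rangle\leq n\int f_0\leq\langle\mathcal G,f_+f_0e_3\rangle .$$
In these pairings we may replace $\mathcal G$ by $\mu/2\pi$, with an error $O(\delta t^3)$. Then \eqref{eq-flux} gives $n=\frac{|\Delta|}{2\pi}(1+O(\theta))$, which is (4) in rescaled variables.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corol}]
Apply Theorem~\ref{thm-main} at the given point, and follow a graph passing within $\delta_*$ of it upward over a height $\ell_*$. If the point reached lies in $\Omega_{\rm bulk}$, apply the theorem there. By its assertions (1) and (2), a graph of the new family passes within $2\delta_*$ of that point. Pass to this graph through a horizontal correction, of size at most $3\delta_*$, that decays linearly over a height $\ell_B$. The slope stays below $2t^{-c}$, and the curve stays within $4\delta_*$ of the zeros. Since $\Omega$ is bounded, the curve leaves $\Omega_{\rm bulk}$ after finitely many steps. The same construction works downward. This proves (1).

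In (2), the circle $\partial\Delta$ is at distance more than $\delta_*$ from the graphs, so its degree is the number of graphs crossing $\Delta$. If $\Delta$ contains a point of $\mathcal V$, some graph passes within $\delta_*$ of that point, and it crosses $\Delta$.
\end{proof}

\end{document}
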